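\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Generic continuous spectrum without repetition]{Generic continuous spectrum for ergodic Schr\"{o}dinger operators without repetition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Ergodic Schr\"{o}dinger operators, singular continuous spectrum, density of states, Gordon lemma}
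\subjclass[2020]{Primary: 47B36, Secondary: 37A30, 47B80}

\begin{abstract}
We study Schr\"{o}dinger operators on $\ell^2(\Z^d)$ whose potentials are obtained by sampling a continuous function $f$ along the orbits of a measure-preserving action. For $d=1$, Avila and Damanik proved that a generic $f$ gives no absolutely continuous spectrum. Boshernitzan and Damanik proved that a generic $f$ gives no eigenvalues, provided that the orbits have a repetition property which allows the use of Gordon's lemma.

We remove the repetition hypothesis. For every $d$ and every probability-preserving $\Z^d$-action on a compact metric space, a generic continuous $f$ almost surely gives no eigenvalues. Purely singular continuous spectrum is therefore generic over every aperiodic ergodic homeomorphism. Also, Anderson localization, in any dimension and at any disorder, is destroyed almost surely by arbitrarily small stationary perturbations.

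We also show that over any irrational circle rotation, absence of eigenvalues remains generic under every modulus of continuity weaker than Lipschitz, for all coupling constants at once.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Eigenvalues of an ergodic Schr\"{o}dinger operator are usually attributed to disorder in the potential, and their absence to repetition. The standard form of the second principle is Gordon's lemma (\cite{gordon}): a one-dimensional operator has no eigenvalues if its potential shows three nearly identical consecutive blocks around the origin at infinitely many scales.

One way to test these principles is to fix the dynamics and ask what happens for a typical sampling function. Let $T$ be an action of $\Z^d$ on a compact metric space $\Omega$ which preserves a probability measure $\mu$. A function $f:\Omega\to\R$ defines the operators
\[
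(H_{f,\omega}u)(n)=\sum_{|m-n|_1=1}u(m)+f(T^n\omega)u(n),\qquad u\in\ell^2(\Z^d),\quad \omega\in\Omega.
\]
A property is \textbf{generic} if it holds on a dense $G_\delta$ set; unless we say otherwise, the ambient space is $C(\Omega)$ with the supremum norm. For an aperiodic ergodic homeomorphism, Avila and Damanik (\cite{AD}) showed that the spectrum is generically singular. Their theorem leaves the choice between point spectrum and singular continuous spectrum undecided.

Boshernitzan and Damanik (\cite{BD}) decided it for systems with what they call the metric repetition property, by showing that a generic $f$ then almost surely satisfies the hypothesis of Gordon's lemma. This covers all minimal translations of tori. It covers the skew-shift exactly when the frequency is not badly approximable, and it does not cover Bernoulli shifts or hyperbolic toral automorphisms. To our knowledge the generic spectral type has remained open in each of these remaining cases. In the last two, the results for regular $f$ point towards eigenvalues (\cite{CKM}, \cite{BS}, \cite{ADZ}). For $d\geq2$, absence of eigenvalues is known for quasi-periodic operators with extremely well approximable frequencies (\cite{GN}, \cite{FH}), again by periodic approximation.

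Our main result is that no hypothesis on the dynamics is needed.

\begin{theorem}\label{main}
Let $d\geq1$, and let $T$ be an action of $\Z^d$ by Borel bijections of a compact metric space $\Omega$ which preserves a Borel probability measure $\mu$. Then the set of $f\in C(\Omega)$ such that $H_{f,\omega}$ has no eigenvalues for $\mu$-almost every $\omega$ is a dense $G_\delta$.
\end{theorem}

Together with \cite{AD}, this determines the generic spectral type in dimension one.

\begin{corollary}\label{sc}
Let $d=1$, let $T$ be a homeomorphism, and let $\mu$ be ergodic and non-atomic. For generic $f\in C(\Omega)$, the operator $H_{f,\omega}$ has purely singular continuous spectrum for $\mu$-almost every $\omega$.
\end{corollary}

The theorem also applies to independent potentials. These have pure point spectrum for $d=1$ (\cite{CKM}), and for all $d$ when the distribution is regular and the disorder is large (\cite{AM}).

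\begin{corollary}\label{anderson}
Let $(\omega_n)_{n\in\Z^d}$ be independent and identically distributed, with values in a compact set $K\subset\R$, and let $T$ be the shift. For every $\delta>0$ there is a continuous $g:K^{\Z^d}\to(-\delta,\delta)$ such that the operator with potential $\omega_n+g(T^n\omega)$ almost surely has no eigenvalues.
\end{corollary}

It has long been known that localized families can contain a topologically large set of operators without eigenvalues (\cite{simon}, \cite{dRMS}), but those operators form a null set. In Corollary~\ref{anderson} the conclusion holds with probability one. Stationarity is essential for such statements, since for an arbitrary bounded potential an isolated eigenvalue survives all small perturbations. (See \cite{AD26} for a recent genericity theorem in the opposite direction.)

Our proof of Theorem~\ref{main} has a loose parallel in the work of Hetzel and Pavlov (\cite{HP}) on codings of circle rotations by two intervals, which refines that of Kaminaga (\cite{kaminaga}). In their argument, repetition at a given scale can fail only near the finitely many places where the coding jumps. They estimate how much a neighborhood of these places can cover, and eigenvalues are excluded as soon as a fixed amount is left uncovered at infinitely many scales. They also find codings for which nothing is left and no long block repeats three times.

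We apply a two-interval coding to the \emph{energy} instead of the phase. The required covering estimate then says that the density of states cannot concentrate near the jumps, and this is true for every system by a counting argument of Delyon and Souillard (\cite{DS}). Gordon's lemma is no longer available, and the new step which replaces it is Proposition~\ref{balance}. It shows that a small change of $f$ makes most spectral measures give almost equal weight to the two symbols. A dominant atom away from the jumps makes such a balance impossible.

For circle rotations, the gap count of \cite{HP} can be used directly. It gives a conclusion which is stronger than Theorem~\ref{main} in both regularity and dependence on the coupling constant. The space $C_\kappa(\T)$ is described in Definition~\ref{modulus}; for $\kappa(t)=t^\gamma$ with $0<\gamma<1$ it is the little H\"{o}lder space.

\begin{theorem}\label{holder}
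Let $T$ be the rotation of $\T=\R/\Z$ by any irrational $\alpha$, and let $\kappa$ be a positive nondecreasing function with $\kappa(t)/t\to\infty$ as $t\to0$. For generic $f\in C_\kappa(\T)$ and Lebesgue almost every $x$, none of the operators $H_{\lambda f,x}$, $\lambda\in\R$, has an eigenvalue.
\end{theorem}

These results suggest two questions. In Theorem~\ref{main}, `almost every' cannot be replaced by `every' (Example~\ref{every}), but our counterexample is not minimal.

\begin{question}
If $T$ is a minimal homeomorphism, does a generic $f\in C(\Omega)$ give no eigenvalues for every $\omega$?
\end{question}

Theorem~\ref{holder} fails in $C^2(\T)$, because cosine-like functions give localization at large coupling and Diophantine frequency (\cite{sinai}, \cite{FV}). We do not know what happens in between.

\begin{question}
For Diophantine $\alpha$, does Theorem~\ref{holder} already fail in $C^1(\T)$?
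\end{question}

\section{Definitions and preliminaries}\label{sec:defs}

Throughout Sections~\ref{sec:defs} and \ref{sec:proofs}, $(\Omega,T,\mu)$ is as in Theorem~\ref{main}. We write $B(\Omega)$ for the Banach space of bounded real Borel functions on $\Omega$, with the supremum norm $\|\cdot\|$.

For a bounded $V:\Z^d\to\R$, let $H_V$ be the Schr\"{o}dinger operator with potential $V$, and let $\nu_V$ be the spectral measure of the vector $\delta_0$. It is a probability measure supported in $[-\|V\|-2d,\|V\|+2d]$. When $V(n)=f(T^n\omega)$ we write $H_{f,\omega}$ and $\nu_{f,\omega}$. The matrix entries satisfy
\begin{equation}\label{cov}
H_{f,T^n\omega}(a,b)=H_{f,\omega}(a+n,b+n),
\end{equation}
so $\nu_{f,T^n\omega}$ is the spectral measure of $\delta_n$ for $H_{f,\omega}$.

\begin{definition}
For $f\in B(\Omega)$, the \textbf{density of states} and the \textbf{pair measure} are the probability measures
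\[
N_f=\int\nu_{f,\omega}\,d\mu(\omega)\ \text{ on }\R,\qquad m_f=\int\nu_{f,\omega}\times\nu_{f,\omega}\,d\mu(\omega)\ \text{ on }\R^2.
\]
The \textbf{diagonal mass} is
\[
D(f)=m_f\{(E,E'):E=E'\}=\int\sum_E\nu_{f,\omega}(\{E\})^2\,d\mu(\omega).
\]
\end{definition}

Both marginals of $m_f$ equal $N_f$. The measurability needed for these definitions follows from the first statement of the next lemma.

\begin{lemma}\label{cont}
The map $V\mapsto\nu_V$ is continuous from $[-M,M]^{\Z^d}$, with the product topology, to the weak topology on measures. If $f_k,f\in B(\Omega)$ are uniformly bounded and $f_k\to f$ almost everywhere, then $m_{f_k}\to m_f$ weakly and $\limsup D(f_k)\leq D(f)$.
\end{lemma}

\begin{proof}
The measures $\nu_V$ have a common compact support, and each of their moments is a polynomial in finitely many values of $V$. This gives the first statement. In the second, invariance of $\mu$ shows that for almost every $\omega$ we have $f_k(T^n\omega)\to f(T^n\omega)$ for all $n$. Dominated convergence gives $m_{f_k}\to m_f$, and the last inequality holds because the diagonal is closed.
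\end{proof}

\begin{lemma}\label{diag}
The operator $H_{f,\omega}$ has no eigenvalues for almost every $\omega$ if and only if $D(f)=0$.
\end{lemma}

\begin{proof}
An operator on $\ell^2(\Z^d)$ has an eigenvalue exactly when the spectral measure of some $\delta_n$ has an atom. Now use (\ref{cov}) and invariance of $\mu$.
\end{proof}

The following fact is our covering estimate. A quantitative form is due to Craig and Simon (\cite{CS}). We include a proof, which is the argument of \cite{DS} followed by compactness.

\begin{lemma}\label{dos}
For all $M,\eta>0$ there is $r>0$ such that $N_f(J)<\eta$ for every $f\in B(\Omega)$ with $\|f\|\leq M$ and every interval $J$ of length at most $r$.
\end{lemma}

\begin{proof}
For a shift-invariant probability measure $P$ on $[-M,M]^{\Z^d}$, put $N_P=\int\nu_V\,dP(V)$. We first show that $N_P$ has no atoms. Fix $E$, and let $\Pi_V$ be the orthogonal projection onto $\ker(H_V-E)$. For $L\geq5$, let $\Lambda=\{1,\ldots,L\}^d$ and $\Lambda'=\{3,\ldots,L-2\}^d$.

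Suppose that $u\in\ker(H_V-E)$ vanishes on $\Lambda\setminus\Lambda'$ but not on $\Lambda$. Choose $n\in\Lambda'$ with $u(n)\neq0$ and with the smallest possible first coordinate. Apart from $n$, every site in the eigenvalue equation at $n-(1,0,\ldots,0)$ lies in $\Lambda$ and has a smaller first coordinate. That equation gives $u(n)=0$, a contradiction.

It follows that $1_\Lambda\Pi_V1_\Lambda$ has rank at most $L^d-(L-4)^d$. Its norm is at most $1$, so its trace obeys the same bound. The $P$-average of this trace is $L^dN_P(\{E\})$, and letting $L\to\infty$ gives $N_P(\{E\})=0$.

If the lemma were false, there would be $f_k$ with $\|f_k\|\leq M$ and intervals $J_k$ with $|J_k|\to0$ and $N_{f_k}(J_k)\geq\eta$. Let $P_k$ be the law of $(f_k(T^n\omega))_{n\in\Z^d}$, so that $N_{P_k}=N_{f_k}$. Along a subsequence, $P_k$ converges weakly to a shift-invariant $P$, and $J_k$ converges to a point $E$. By Lemma~\ref{cont}, $N_{P_k}\to N_P$. Every closed interval of positive length centered at $E$ then has $N_P$-measure at least $\eta$, so $N_P$ has an atom.
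\end{proof}

We will quote the following two results. The first is used only for statements about singular continuous spectrum, and the second only in Section~\ref{sec:holder}.

\begin{theorem}[\cite{AD}]\label{ADthm}
If $d=1$, $T$ is a homeomorphism, and $\mu$ is ergodic and non-atomic, then for generic $f\in C(\Omega)$ the operator $H_{f,\omega}$ has no absolutely continuous spectrum for almost every $\omega$.
\end{theorem}

\begin{definition}
A bounded $V:\Z\to\R$ is a \textbf{Gordon potential} if there are positive integers $p_k\to\infty$ such that for every $C>0$,
\[
\lim_{k\to\infty}C^{p_k}\max_{-p_k<i\leq0}|V(i)-V(i\pm p_k)|=0.
\]
\end{definition}

\begin{lemma}[\cite{gordon}; see also \cite{BD}]\label{gordonlem}
If $V$ is a Gordon potential, then $H_V$ has no eigenvalues.
\end{lemma}

\section{Proofs}\label{sec:proofs}

We will cover the set of $f\in B(\Omega)$ with $D(f)>0$ by countably many closed sets, and then show that each of them has empty interior. The passage to continuous functions comes last. The closed sets record that, in some window of energies, the diagonal part of the pair measure outweighs the rest.

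Fix a smooth function $\theta:\R\to[0,1]$, supported in $[-1,1]$, with $\sum_{j\in\Z}\theta(E-j)^2=1$ for all $E$.

\begin{definition}
A \textbf{window} is a function $\chi_{k,j}(E)=\theta(kE-j)$, where $k\geq1$ and $j$ are integers. The \textbf{excess} of $f\in B(\Omega)$ in a window $\chi$ is
\[
e_\chi(f)=\int_{E=E'}\chi(E)\chi(E')\,dm_f-\int_{E\neq E'}\chi(E)\chi(E')\,dm_f.
\]
\end{definition}

\begin{lemma}\label{excess}
Each $e_\chi$ is upper semicontinuous on $B(\Omega)$. If $D(f)>0$, then $e_\chi(f)>0$ for some window $\chi$.
\end{lemma}

\begin{proof}
The excess is twice the integral of $\chi(E)\chi(E')$ over the diagonal, minus its integral over $\R^2$. By Lemma~\ref{cont}, the first integral is upper semicontinuous in $f$ and the second is continuous.

For fixed $k$, the function $\sum_j\chi_{k,j}(E)\chi_{k,j}(E')$ equals $1$ on the diagonal. It is at most $1$ everywhere by the Cauchy--Schwarz inequality, and it vanishes when $|E-E'|>2/k$. Therefore
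\[
\sum_je_{\chi_{k,j}}(f)\geq D(f)-m_f\{(E,E'):0<|E-E'|\leq2/k\}.
\]
The last term tends to $0$ as $k\to\infty$. If $D(f)>0$, some summand on the left is thus positive for large $k$.
\end{proof}

Next we compute how the density of states responds to a change of $f$. The formula is an averaged version of the Hellmann--Feynman identity. For a real $\varphi\in C^1(\R)$, define $F:B(\Omega)\to\R$ and $G:B(\Omega)\to B(\Omega)$ by
\[
F(f)=\int\varphi\,dN_f,\qquad G(f)(\omega)=\int\varphi'\,d\nu_{f,\omega}.
\]

\begin{lemma}\label{variation}
For all $f,g\in B(\Omega)$,
\[
F(f+g)-F(f)=\int_0^1\int g\cdot G(f+sg)\,d\mu\,ds.
\]
\end{lemma}

\begin{proof}
All the spectral measures involved are supported in one compact interval, on which $\varphi$ is a $C^1$-limit of polynomials. So it is enough to treat $\varphi(E)=E^k$ with $k\geq1$. Write $H_\omega=H_{f+sg,\omega}$. Then
\[
\frac{d}{ds}H_\omega^k(0,0)=\sum_{j=0}^{k-1}\ \sum_{|n|_1\leq k}H_\omega^j(0,n)\,g(T^n\omega)\,H_\omega^{k-1-j}(n,0).
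\]
Integrate over $\omega$, and replace $\omega$ by $T^{-n}\omega$ in the terms with index $n$. By (\ref{cov}) and invariance of $\mu$, we obtain
\[
\frac{d}{ds}F(f+sg)=\sum_{j=0}^{k-1}\int g(\omega)\sum_nH_\omega^{k-1-j}(0,-n)H_\omega^j(-n,0)\,d\mu=\int g(\omega)\,kH_\omega^{k-1}(0,0)\,d\mu.
\]
The right side is $\int g\cdot G(f+sg)\,d\mu$, as required.
\end{proof}

So $G$ is the gradient of $F$ for the inner product of $L^2(\mu)$, and this gradient is bounded in the supremum norm. We can therefore follow it while staying uniformly close to the starting point. If $\varphi$ is small, then $F$ has little room to increase, and the gradient must become small somewhere on the way.

\begin{proposition}\label{balance}
Let $\psi:\R\to[-1,1]$ be smooth and compactly supported, and let $\varphi$ be a primitive of $\psi$. For every $f_0\in B(\Omega)$ and $\delta>0$,
\[
\inf_{\|f-f_0\|\leq\delta}\ \int\Big(\int\psi\,d\nu_{f,\omega}\Big)^2d\mu(\omega)\leq\frac{2\sup|\varphi|}{\delta}.
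\]
\end{proposition}

\begin{proof}
The quantity under the infimum is $\int G(f)^2\,d\mu$, and $\|G(f)\|\leq1$ for all $f$. Write $\psi(E)=\int\widehat\psi(t)e^{itE}\,dt$. Bounded self-adjoint operators satisfy $\|e^{itA}-e^{itB}\|\leq|t|\,\|A-B\|$, and so
\[
\|G(f)-G(g)\|\leq C\|f-g\|,\qquad\text{where }C=\int|t|\,|\widehat\psi(t)|\,dt<\infty.
\]

Fix $n\geq1$, put $\tau=\delta/n$, and define $f_{i+1}=f_i+\tau G(f_i)$ for $0\leq i<n$. Then $\|f_i-f_0\|\leq\delta$ for all $i$. By Lemma~\ref{variation},
\[
F(f_{i+1})-F(f_i)=\tau\int_0^1\int G(f_i)\,G\big(f_i+s\tau G(f_i)\big)\,d\mu\,ds\geq\tau\int G(f_i)^2\,d\mu-C\tau^2.
\]
We sum over $i$ and use $|F|\leq\sup|\varphi|$ to get
\[
\delta\min_{0\leq i<n}\int G(f_i)^2\,d\mu\leq2\sup|\varphi|+\frac{C\delta^2}{n}.
\]
Now let $n\to\infty$.
\end{proof}

The bound does not involve any derivative of $\psi$. We may therefore apply it to a coding whose jumps are as sharp as we like.

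\begin{definition}
For $0<\rho<1/4$, fix a smooth, odd, $1$-periodic function $\sigma_\rho:\R\to[-1,1]$ which equals $1$ on $[\rho,\frac12-\rho]$. For a window $\chi$ and an integer $q\geq1$, the \textbf{energy coding} and its \textbf{jump set} are
\[
\psi_{q,\rho}(E)=\chi(E)\,\sigma_\rho(qE),\qquad R_{q,\rho}=\tfrac{1}{2q}\Z+\big(-\tfrac{\rho}{q},\tfrac{\rho}{q}\big).
\]
\end{definition}

Outside $R_{q,\rho}$, the value $\sigma_\rho(qE)$ is $1$ or $-1$ according to which half of the circle contains $qE$.

\begin{lemma}\label{coding}
The function $\psi=\psi_{q,\rho}$ has a primitive $\varphi$ with $2\sup|\varphi|\leq A_\chi/q$, where $A_\chi=1+\int|\chi'|$. Moreover, for every $f\in B(\Omega)$,
\[
\int\Big(\int\psi\,d\nu_{f,\omega}\Big)^2d\mu(\omega)\geq e_\chi(f)-N_f(R_{q,\rho}).
\]
\end{lemma}

\begin{proof}
Since $\sigma_\rho$ has mean zero, $S(t)=\int_0^t\sigma_\rho$ vanishes at the integers, and hence $|S|\leq1/2$. Integration by parts gives
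\[
\varphi(E):=\int_{-\infty}^E\psi(t)\,dt=\frac1q\Big(\chi(E)S(qE)-\int_{-\infty}^E\chi'(t)S(qt)\,dt\Big),
\]
which proves the first claim.

The left side of the second claim equals $\int\psi(E)\psi(E')\,dm_f$. On the diagonal we use $\psi(E)^2\geq\chi(E)^2-1_{R_{q,\rho}}(E)$. Off the diagonal we use $\psi(E)\psi(E')\geq-\chi(E)\chi(E')$. The claim follows because the first marginal of $m_f$ is $N_f$.
\end{proof}

We can now combine the upper and lower bounds. The order of the choices matters: the scale $q$ is fixed first, and the jumps are sharpened afterwards.

\begin{theorem}\label{nowhere}
For every window $\chi$ and every $c>0$, the set $\{f\in B(\Omega):e_\chi(f)\geq c\}$ is closed and has empty interior.
\end{theorem}

\begin{proof}
The set is closed by Lemma~\ref{excess}. Let $f_0\in B(\Omega)$ and $\delta>0$, and put $M=\|f_0\|+\delta$. Choose $q$ so large that $A_\chi/(q\delta)<c/2$.

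The number of intervals of $R_{q,\rho}$ which meet $[-M-2d,M+2d]$ is bounded independently of $\rho$, and each has length $2\rho/q$. By Lemma~\ref{dos}, we can choose $\rho$ so that
\[
N_f(R_{q,\rho})<c/2\qquad\text{whenever }\|f\|\leq M.
\]
By Proposition~\ref{balance} and the first part of Lemma~\ref{coding}, there is $f$ with $\|f-f_0\|\leq\delta$ and
\[
\int\Big(\int\psi_{q,\rho}\,d\nu_{f,\omega}\Big)^2d\mu(\omega)<c/2.
\]
The second part of Lemma~\ref{coding} now gives $e_\chi(f)<c$. So the set contains no ball around $f_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
There are countably many windows. By Lemma~\ref{excess}, every $f\in B(\Omega)$ with $D(f)>0$ lies in one of the sets $\{e_\chi\geq1/n\}$. Theorem~\ref{nowhere} and the Baire category theorem show that $\{D=0\}$ is dense in $B(\Omega)$.

Let $U_n=\{f\in C(\Omega):D(f)<1/n\}$, which is open by Lemma~\ref{cont}. To see that it is dense, take $f\in C(\Omega)$ and $\delta>0$, and choose $g\in B(\Omega)$ with $\|g\|\leq\delta$ and $D(f+g)=0$. Continuous functions are dense in $L^1(\mu)$. After truncating and passing to a subsequence, we obtain $g_k\in C(\Omega)$ with $\|g_k\|\leq\delta$ and $g_k\to g$ almost everywhere. By Lemma~\ref{cont}, $D(f+g_k)\to0$, so $f+g_k\in U_n$ for large $k$.

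Thus $\bigcap_nU_n$ is a dense $G_\delta$ subset of $C(\Omega)$. By Lemma~\ref{diag}, it is the set described in the theorem.
\end{proof}

\begin{proof}[Proofs of Corollaries~\ref{sc} and \ref{anderson}]
For the first, intersect the generic sets given by Theorems~\ref{main} and \ref{ADthm}. For the second, apply Theorem~\ref{main} to the shift on $K^{\Z^d}$ with the product measure. Choose $f$ in the resulting dense set with $\sup_\omega|f(\omega)-\omega_0|<\delta$, and let $g(\omega)=f(\omega)-\omega_0$.
\end{proof}

The hopping term of the operator was used in an essential way only in Lemma~\ref{dos}. Without it, the gradient steps would simply move the values of $f$ into the jump set, and the spectrum would remain pure point.

We also note a topological consequence. If the action is continuous and $f\in C(\Omega)$, then $\omega\mapsto\sum_E\nu_{f,T^n\omega}(\{E\})^2$ is upper semicontinuous for each $n$. The set of $\omega$ for which $H_{f,\omega}$ has no eigenvalues is therefore a $G_\delta$. A minimal action has an invariant measure of full support, so for every minimal action and generic $f$ this $G_\delta$ is dense. In \cite{BD} this was proved for $d=1$ under the topological repetition property.

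\section{Regular sampling functions over circle rotations}\label{sec:holder}

The perturbations in Section~\ref{sec:proofs} come with no useful modulus of continuity. For a rotation of the circle we can instead flatten $f$ into a staircase and apply Gordon's lemma. The steps only need to be avoided by a fixed positive proportion of orbits, and this allows us to keep their slopes bounded.

\begin{definition}\label{modulus}
Let $\kappa:(0,1/2]\to(0,\infty)$ be nondecreasing, with $\kappa(t)/t\to\infty$ as $t\to0$. For $f:\T\to\R$ put
\[
\|f\|_\kappa=\|f\|+\sup_{x\neq y}\frac{|f(x)-f(y)|}{\kappa(\dist(x,y))}.
\]
The Banach space $C_\kappa(\T)$ is the closure of the Lipschitz functions in this norm.
\end{definition}

Let $a_k$ be the continued fraction digits of $\alpha$, let $q_k$ be the denominators of its convergents, and let $\epsilon_k=\dist(q_k\alpha,0)$. Write $O(n)=\{i\alpha:0\leq i<n\}\subset\T$. For large $k$ we have the standard relations
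\[
q_{k+1}=a_{k+1}q_k+q_{k-1},\qquad\epsilon_{k-1}=a_{k+1}\epsilon_k+\epsilon_{k+1},\qquad\frac{1}{2q_{k+1}}<\epsilon_k<\frac{1}{q_{k+1}}.
\]
The set $O(q_k)$ cuts the circle into $q_{k-1}$ long gaps of length $\epsilon_{k-1}+\epsilon_k$ and $q_k-q_{k-1}$ short gaps of length $\epsilon_{k-1}$ (see \cite[Section 2]{HP}). In particular, all these gaps have length between $1/(2q_k)$ and $2/q_k$.

The first case of the next lemma is the union bound of \cite{kaminaga}. The second is a count of surviving long gaps, as in \cite[Section 3]{HP}.

\begin{lemma}\label{gaps}
There are denominators $m\leq q$ of convergents of $\alpha$, with $m$ arbitrarily large, for which the set
\[
B_{m,q}=\Big\{x\in\T:\dist(x,O(m+q))>\dist(q\alpha,0)+\frac{1}{5000m}\Big\}
\]
has Lebesgue measure at least $\beta=1/12500$.
\end{lemma}

\begin{proof}
\textbf{Case 1:} $a_{k+1}\geq5$ for infinitely many $k$. For such $k$ take $m=q=q_k$, so that $\epsilon_k<1/(5q)$. The complement of $B_{m,q}$ is a union of $2q$ arcs, of total length at most $4/5+4/5000<1-\beta$.

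\medskip\noindent
\textbf{Case 2:} $a_j\leq4$ for all large $j$. Then $q_{j+1}\leq5q_j$ for large $j$. For large $k$ take $m=q_{k-2}$ and $q=q_k$. The set $O(m+q)$ is obtained by adding $m$ points to $O(q)$, so the number of long gaps of $O(q)$ which receive no new point is at least
\[
q_{k-1}-q_{k-2}\geq q_{k-3}\geq m/5.
\]
Also $\epsilon_{k-1}-\epsilon_k\geq\epsilon_{k+1}>1/(2q_{k+2})\geq1/(1250m)$. Each of these gaps therefore meets $B_{m,q}$ in an arc of length
\[
(\epsilon_{k-1}+\epsilon_k)-2\epsilon_k-\frac{2}{5000m}\geq\frac{1}{2500m}.
\]
The total length is at least $1/12500$.
\end{proof}

\begin{lemma}\label{stairs}
For $m,q$ as in Lemma~\ref{gaps} with $m$ large, there is a $5000$-Lipschitz map $h_m:\T\to\T$ such that $\dist(h_m(y),y)\leq2/m$ for all $y$, and
\[
h_m(x+i\alpha)=h_m(x+(i\pm q)\alpha)\qquad\text{for all }x\in B_{m,q}\text{ and }-q<i\leq0.
\]
\end{lemma}

\begin{proof}
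Let $r=1/(5000m)$. The closed arcs of radius $r$ around the points of $O(m)$ are disjoint. Let $h_m$ send the part of each gap of $O(m)$ outside these arcs to the midpoint of that gap. Let it map each of the arcs affinely onto the arc joining the two neighboring midpoints. Gaps have length less than $2/m$, so $h_m$ moves points by at most $2/m$, and its slope is at most $(2/m)/(2r)=5000$.

If $-q<i\leq0$, then $O(m)-i\alpha\subset O(m+q)$. For $x\in B_{m,q}$, the point $x+i\alpha$ is thus at distance more than $\dist(q\alpha,0)+r$ from $O(m)$. So $h_m$ is constant on the closed arc of radius $\dist(q\alpha,0)$ around $x+i\alpha$, and this arc contains $x+(i\pm q)\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{holder}]
Let $W_n$ be the set of $f\in C_\kappa(\T)$ for which there are an integer $q\geq n$ and a Borel set $B$ of measure at least $\beta$ with
\begin{equation}\label{Wn}
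\sup_{x\in B}\ \max_{-q<i\leq0}|f(x+i\alpha)-f(x+(i\pm q)\alpha)|<n^{-q}.
\end{equation}
This set is open. To prove that it is dense, let $g$ be $L$-Lipschitz. By Lemmas~\ref{gaps} and \ref{stairs}, $g\circ h_m\in W_n$ for arbitrarily large $m$. The difference $g\circ h_m-g$ has supremum norm at most $2L/m$ and Lipschitz constant at most $5001L$. Hence, for every $t_0\in(0,1/2]$,
\[
\|g\circ h_m-g\|_\kappa\leq\frac{2L}{m}+\frac{4L}{m\kappa(t_0)}+5001L\sup_{0<t\leq t_0}\frac{t}{\kappa(t)}.
\]
The right side is as small as we wish if we first take $t_0$ small and then $m$ large. So $W_n$ is dense, and $\bigcap_nW_n$ is a dense $G_\delta$.

Let $f\in\bigcap_nW_n$, and for each $n$ let $B_n$ be a set as in (\ref{Wn}). The set $Y$ of points which lie in infinitely many $B_n$ has measure at least $\beta$. For $x\in Y$ and every $\lambda$, the sequence $i\mapsto\lambda f(x+i\alpha)$ is a Gordon potential, so $H_{\lambda f,x}$ has no eigenvalues by Lemma~\ref{gordonlem}. By (\ref{cov}), the same holds for all $x\in Y+\Z\alpha$. This set has full measure because the rotation is ergodic.
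\end{proof}

\section{Systems without repetition}\label{sec:examples}

We finish by checking that Theorem~\ref{main} cannot be obtained from Gordon's lemma, and that its exceptional null set is necessary. In this section $d=1$, $\Omega\subset\{0,1\}^\Z$ is a subshift, and $T$ is the shift. Consider the nonempty open set
\[
\mathcal{O}=\{f\in C(\Omega):|f(\omega)-\omega_0|<1/3\text{ for all }\omega\in\Omega\}.
\]

\begin{lemma}\label{round}
If $f\in\mathcal{O}$ and $i\mapsto f(T^i\omega)$ is a Gordon potential, then there are infinitely many $q$ such that $\omega_{i-q}=\omega_i=\omega_{i+q}$ for all $-q<i\leq0$.
\end{lemma}

\begin{proof}
If $\omega_i\neq\omega_j$, then $|f(T^i\omega)-f(T^j\omega)|>1/3$.
\end{proof}

\begin{example}
Let $\Omega$ be the subshift which codes the rotation by $\sqrt2-1$ by an interval of length $\sqrt2/2$ and its complement. Hetzel and Pavlov showed that $\Omega$ contains no word $www$ with $w$ long (\cite[Theorem 5.1]{HP}). By Lemma~\ref{round}, no $f\in\mathcal{O}$ and no $\omega\in\Omega$ give a Gordon potential. Nevertheless, by Corollary~\ref{sc}, a generic $f\in\mathcal{O}$ almost surely gives purely singular continuous spectrum. Our argument does not decide what happens for the single function $f(\omega)=\omega_0$, which is the subject of a question in \cite{HP}.
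\end{example}

\begin{example}
Let $\Omega=\{0,1\}^\Z$ with the uniform Bernoulli measure. For a given $q$, the event in Lemma~\ref{round} has probability $4^{-q}$. By the Borel--Cantelli lemma, for almost every $\omega$, no $f\in\mathcal{O}$ and no shift of $\omega$ give a Gordon potential. The function $f(\omega)=\omega_0$ almost surely gives pure point spectrum (\cite{CKM}), while a generic $f\in\mathcal{O}$ almost surely gives purely singular continuous spectrum.
\end{example}

\begin{example}\label{every}
Again let $\Omega=\{0,1\}^\Z$, and let $\omega^*$ be the sequence with a single $1$, at the origin. Suppose that $|f(\omega)-10\omega_0|<1$ for all $\omega$. Then $H_{f,\omega^*}$ is a rank one perturbation of an operator of norm at most $3$, so its essential spectrum lies in $[-3,3]$. Since $\langle\delta_0,H_{f,\omega^*}\delta_0\rangle>9$, it has an eigenvalue. Thus, on a nonempty open set of sampling functions, the exceptional set of $\omega$ in Theorem~\ref{main} is not empty.
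\end{example}

\begin{thebibliography}{99}

\bibitem{AM} M. Aizenman and S. Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. \textbf{157} (1993), 245--278.

\bibitem{AD} A. Avila and D. Damanik, \emph{Generic singular spectrum for ergodic Schr\"{o}dinger operators}, Duke Math. J. \textbf{130} (2005), 393--400.

\bibitem{AD26} A. Avila and D. Damanik, \emph{Pure point spectrum is generic}, preprint (2026), arXiv:2606.12121.

\bibitem{ADZ} A. Avila, D. Damanik, and Z. Zhang, \emph{Schr\"{o}dinger operators with potentials generated by hyperbolic transformations: II. Large deviations and Anderson localization}, preprint (2024).

\bibitem{BD} M. Boshernitzan and D. Damanik, \emph{Generic continuous spectrum for ergodic Schr\"{o}dinger operators}, Comm. Math. Phys. \textbf{283} (2008), 647--662.

\bibitem{BS} J. Bourgain and W. Schlag, \emph{Anderson localization for Schr\"{o}dinger operators on $\Z$ with strongly mixing potentials}, Comm. Math. Phys. \textbf{215} (2000), 143--175.

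\bibitem{CKM} R. Carmona, A. Klein, and F. Martinelli, \emph{Anderson localization for Bernoulli and other singular potentials}, Comm. Math. Phys. \textbf{108} (1987), 41--66.

\bibitem{CS} W. Craig and B. Simon, \emph{Log H\"{o}lder continuity of the integrated density of states for stochastic Jacobi matrices}, Comm. Math. Phys. \textbf{90} (1983), 207--218.

\bibitem{dRMS} R. del Rio, N. Makarov, and B. Simon, \emph{Operators with singular continuous spectrum. II. Rank one operators}, Comm. Math. Phys. \textbf{165} (1994), 59--67.

\bibitem{DS} F. Delyon and B. Souillard, \emph{Remark on the continuity of the density of states of ergodic finite difference operators}, Comm. Math. Phys. \textbf{94} (1984), 289--291.

\bibitem{FH} Y. Fan and R. Han, \emph{Generic continuous spectrum for multi-dimensional quasiperiodic Schr\"{o}dinger operators with rough potentials}, J. Spectr. Theory \textbf{8} (2018), 1635--1645.

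\bibitem{FV} Y. Forman and T. VandenBoom, \emph{Localization and Cantor spectrum for quasiperiodic discrete Schr\"{o}dinger operators with asymmetric, smooth, cosine-like sampling functions}, Mem. Amer. Math. Soc.

\bibitem{gordon} A. Ya. Gordon, \emph{The point spectrum of the one-dimensional Schr\"{o}dinger operator}, Uspekhi Mat. Nauk \textbf{31} (1976), no. 4, 257--258.

\bibitem{GN} A. Ya. Gordon and A. Nemirovski, \emph{Absence of eigenvalues for quasi-periodic lattice operators with Liouville frequencies}, Int. Math. Res. Not. IMRN (2017), 2948--2963.

\bibitem{HP} L. Hetzel and R. Pavlov, \emph{Periodic structure and Schr\"{o}dinger operators for codings of circle rotations}, preprint (2026), arXiv:2609.00301.

\bibitem{kaminaga} M. Kaminaga, \emph{Absence of point spectrum for a class of discrete Schr\"{o}dinger operators with quasiperiodic potential}, Forum Math. \textbf{8} (1996), 63--69.

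\bibitem{simon} B. Simon, \emph{Operators with singular continuous spectrum. I. General operators}, Ann. of Math. (2) \textbf{141} (1995), 131--145.

\bibitem{sinai} Ya. G. Sinai, \emph{Anderson localization for one-dimensional difference Schr\"{o}dinger operator with quasiperiodic potential}, J. Statist. Phys. \textbf{46} (1987), 861--909.

\end{thebibliography}

\end{document}
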